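\documentclass[a4paper]{amsart}
\usepackage{amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\wid}{width}

\begin{document}

\title{Scalar and mean curvature comparison for bands in all dimensions}
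\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp scalar and mean curvature comparison theorem for Riemannian
bands, including rigidity, in every dimension $n\geq3$ and under a topological
hypothesis which is also necessary. For $n\geq5$, the width bound $2\pi/n$ holds on
$Y^{n-1}\times[-1,1]$ if and only if $Y\times S^1$ has no metric of positive scalar
curvature. We also prove Gromov's band width conjecture and Rosenberg's
$S^1$-stability conjecture for spin and for totally nonspin manifolds $Y$ of
dimension $11$, one dimension beyond the known range of generic regularity.
\end{abstract}

\maketitle

\section{Introduction}

A lower bound on scalar curvature can limit the distance between two parts of the
boundary of a manifold. We study this in the following setting, due to Gromov
\cite{Gro18}.

\begin{definition}
A \emph{band} is a compact connected manifold $X$ whose boundary is divided into two
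non-empty unions of components, $\p_-X$ and $\p_+X$. Their distance in a Riemannian
metric $g$ is called $\wid(X,g)$.
\end{definition}

The mean curvature $H$ of the boundary of a domain is the tangential divergence of
the outer unit normal $\eta$, so that it equals $n-1$ for the unit ball in $\R^n$.
\emph{Mean convex} means $H>0$, and \emph{psc} stands for positive scalar curvature.

Let $Y^{n-1}$ be a closed connected manifold with no psc metric, where $n\neq5$. Three
conjectures predict that this obstruction survives when a dimension is added.
\begin{itemize}
\item[$\triangleright$] \emph{Band width} \cite[11.12, Conjecture C]{Gro18}: a metric on
$Y\times[-1,1]$ with $\Sc\geq n(n-1)$ has width at most $2\pi/n$.
\item[$\triangleright$] \emph{$S^1$-stability} \cite[Conjecture 1.24]{Ro07}: $Y\times S^1$
has no psc metric.
\item[$\triangleright$] \emph{Rosenberg--Stolz} \cite[Conjecture 7.1]{RS94}: $Y\times\R$
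has no complete psc metric.
\end{itemize}
Following Gromov \cite{Gro19} and Cecchini and Zeidler \cite{CZ24}, R\"ade obtained the
width bound from a comparison with warped products. His main theorem contains the
following statement as its model case.

\begin{theorem}[\cite{Ra23}]\label{thm:raede}
Let $(X^n,g)$ be an oriented Riemannian band with $n\leq7$, in which no closed
hypersurface separating $\p_-X$ from $\p_+X$ admits psc. Let
$-\frac\pi n<\ell_-<\ell_+<\frac\pi n$. If
\begin{itemize}
\item[$\triangleright$] $\Sc(X,g)\geq n(n-1)$,
\item[$\triangleright$] $H(\p_\pm X,g)\geq\mp(n-1)\tan(n\ell_\pm/2)$,
\end{itemize}
then $\wid(X,g)\leq\ell_+-\ell_-$.
\end{theorem}

The proof needs a smooth $\mu$-bubble, which is why $n\leq7$. The equality case was
left open \cite[Remark 2.4]{Ra23}. The Rosenberg--Stolz conjecture was treated in the
same range in \cite{CRZ23}. Generic regularity, due in its latest form to Chodosh,
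Mantoulidis, Schulze and Wang \cite{CMSW25}, carries the minimal hypersurface method
up to $n=11$. Beyond that, the sharp width estimates we know of are tied to a
particular obstruction. They use the Dirac operator on spin bands \cite{CZ24}, or a
dimension descent through singular hypersurfaces, which Bi and Zhu \cite{BZ26}
developed for enlargeable manifolds after \cite{BHHSZ26,BW26}; see \cite{Jia26} for
Schoen--Yau--Schick manifolds. Rigidity theorems under index-theoretic or
low-dimensional hypotheses appear in \cite{CZ24,Gl23,EGM21}.

In this article we determine, in every dimension $n\geq3$, exactly which bands satisfy
the comparison theorem, and we prove rigidity for all of them. Orientability and spin
structures play no role. For $n\geq5$ it follows that the three conjectures are
equivalent for each individual $Y$. We then prove them when $n=12$ and $Y$ is spin or
totally nonspin.

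We do not look for a smooth psc hypersurface. Instead we show that a band which is too
wide contains a sub-band with a psc metric and mean convex boundary. The two sides of
this sub-band are $\mu$-bubbles. We arrange that their singular points lie where the
prescribed mean curvature is large, and there they can be cut off. The minimizing
property survives as a trace inequality, which makes the conformal Laplacian positive
with exactly the right constant. No stability inequality is used in this step.

We do not prove Theorem \ref{thm:raede} in all dimensions under its original hypothesis.
By our results that statement is equivalent, for $n\geq6$, to $S^1$-stability. For
oriented $Y$ we leave this open when $\dim Y\geq12$, and when $\dim Y=11$ and $Y$ is
nonspin with spin universal cover. (Xu \cite{Xu26} has announced $S^1$-stability when
$\chi(Y)=0$; see however LeBrun's four-dimensional counterexamples \cite{LeB26}. We make
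no use of that announcement.)

\section{Comparison Results}\label{sec:results}

We now state the comparison theorem and the topological results that go with it.

\begin{definition}
A \emph{cut} of a band $X$ is a compact submanifold $D$ of codimension zero which
contains a neighbourhood of $\p_-X$ and is disjoint from $\p_+X$. We write $\p D$ for
its frontier in $X$, a closed separating hypersurface. A \emph{sub-band} is a set
$\Omega=D_+\setminus\inte D_-$, where $D_-\subset\inte D_+$ are cuts; it may be
disconnected, and $\p_\pm\Omega=\p D_\pm$. We call $X$ \emph{obstructed} if no sub-band
admits a psc metric with mean convex boundary.
\end{definition}

\begin{definition}[\cite{Ra23}]
Let $(N^{n-1},g_N)$ be closed and scalar flat, let $\varphi:[a,b]\to(0,\infty)$ be smooth,
and put $h_\varphi=(n-1)\varphi'/\varphi$. We call
$(M,g_\varphi)=(N\times[a,b],\varphi^2g_N+dt^2)$ a \emph{model space} if its scalar
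curvature is constant and either $h_\varphi'<0$ ($\varphi$ is \emph{strictly
$\log$-concave}) or $h_\varphi'=0$ ($\varphi$ is \emph{$\log$-constant}).
\end{definition}

The curvatures of a model space satisfy
\begin{equation}\label{eq:model}
\Sc(M,g_\varphi)+\tfrac n{n-1}h_\varphi^2+2h_\varphi'=0,\qquad
H(\p_+M)=h_\varphi(b),\qquad H(\p_-M)=-h_\varphi(a).
\end{equation}

\begin{maintheorem}
Let $n\geq3$, let $X^n$ be an obstructed band with a Riemannian metric $g$, and let
$(M^n,g_\varphi)$ be a model space with $\varphi:[a,b]\to(0,\infty)$. Suppose that
\begin{itemize}
\item[$\triangleright$] $\Sc(X,g)\geq\Sc(M,g_\varphi)$,
\item[$\triangleright$] $H(\p_\pm X,g)\geq H(\p_\pm M,g_\varphi)$.
\end{itemize}
\begin{enumerate}
\item If $\varphi$ is strictly $\log$-concave, then $\wid(X,g)\leq b-a$. If equality holds,
then $(X,g)$ is isometric to $(\hat N\times[a,b],\varphi^2\hat g+dt^2)$ with
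$(\hat N,\hat g)$ closed and Ricci flat.
\item If $\varphi$ is $\log$-constant, with $\varphi'/\varphi=\kappa$, then $(X,g)$ is
isometric to $(\hat N\times[0,w],e^{2\kappa t}\hat g+dt^2)$ for some $w>0$, with
$(\hat N,\hat g)$ closed and Ricci flat.
\end{enumerate}
\end{maintheorem}

\begin{remark}
By Proposition \ref{prop:criteria} below, every band covered by the main theorem of
\cite{Ra23} with $n\geq3$ is obstructed. So our theorem contains that one, and it
confirms the rigidity expected there.
\end{remark}

\subsection{Width estimates}
Take $\varphi(t)=\cos(nt/2)^{2/n}$ on $[\ell_-,\ell_+]$. This model has scalar curvature
$n(n-1)$, and the mean curvature of its boundary tends to $-\infty$ as
$\ell_\pm\to\pm\pi/n$. The Main Theorem therefore gives the first half of the following
dichotomy. The second half shows that its hypothesis cannot be weakened.

\begin{theorem}\label{thm:dichotomy}
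Let $X^n$ be a band with $n\geq3$. If $X$ is obstructed, every metric on $X$ with
$\Sc\geq n(n-1)$ has width less than $2\pi/n$. Otherwise there are such metrics of
arbitrarily large width.
\end{theorem}

\subsection{Topological results}
An oriented manifold is \emph{totally nonspin} if its universal cover is not spin.

\begin{proposition}\label{prop:criteria}
A band $X^n$ with $n\geq3$ is obstructed in each of the following cases.
\begin{enumerate}
\item No closed separating hypersurface of the band $X\times S^1$ admits psc.
\item No closed separating hypersurface of $X$ admits psc, and one of the following
holds: $n\leq7$; $X$ is oriented and $n\leq11$; $X$ is spin or totally nonspin and $n=12$.
\end{enumerate}
\end{proposition}

\begin{corollary}\label{cor:equiv}
For a closed connected manifold $Y^{n-1}$ with $n\geq5$, the following are equivalent.
\begin{enumerate}
\item $Y\times S^1$ has no psc metric.
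\item $Y\times[-1,1]$ is obstructed.
\item Every metric on $Y\times[-1,1]$ with $\Sc\geq n(n-1)$ has width less than $2\pi/n$.
\item $Y\times\R$ has no complete psc metric.
\end{enumerate}
\end{corollary}

\begin{remark}
Thus every obstruction to psc on closed manifolds which is stable under products with
$S^1$ yields the sharp comparison theorem with rigidity. This applies to enlargeable
manifolds by \cite{BZ26}. Granting the recent preprint \cite{OAI26}, it applies to all
closed aspherical manifolds.
\end{remark}

\begin{theorem}\label{thm:eleven}
Let $Y$ be a closed connected oriented manifold with no psc metric. Suppose that
$5\leq\dim Y\leq10$, or that $\dim Y=11$ and $Y$ is spin or totally nonspin. Then
$Y\times S^1$ has no psc metric. Hence all statements of Corollary \ref{cor:equiv} hold for $Y$.
\end{theorem}

For $\dim Y\leq10$ the first assertion is a known consequence of \cite{CMSW25} and
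surgery. The case $\dim Y=11$ is the new one.

\section{$\mu$-bubbles}\label{sec:bubbles}

\subsection{Basics}
Let $(X^n,g)$ be a Riemannian band and $D$ a cut. Let $k$ be a smooth function on $D$ with
$H(\p D)>k$ and $H(\p_-X)>-k$. A \emph{$\mu$-bubble for $k$ in $D$} is a minimizer of
\[
\A_k(E)=\Per(E)-\int_Ek
\]
among the Caccioppoli sets $E\subset D$ which contain a neighbourhood of $\p_-X$. Here
$\Per$ is the perimeter in $X\setminus\p X$. We represent $E$ by a closed set whose frontier
$\p E$ is the support of the perimeter measure. We use three standard facts, valid in
every dimension. The first is the barrier argument of \cite[Lemma 4.2]{Ra23}. For the
other two see \cite{Giu84} and \cite[Part III]{Mag12}.
\begin{itemize}
\item[(B1)] $\mu$-bubbles exist, and $\p E$ is disjoint from $\p D\cup\p_-X$.
\item[(B2)] $\p E$ has finite $\Ha^{n-1}$-measure. Outside a compact singular set $S$,
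which is empty for $n\leq7$, it is a smooth hypersurface with $H=k$. A point of $\p E$
which is nearest to some nearby point of $\inte E$ is not in $S$.
\item[(B3)] Suppose that $\Per(E_j)\leq\Per(G)+\Lambda\vol(E_j\triangle G)$ whenever
$E_j\triangle G$ is relatively compact in $X\setminus\p X$, with $\Lambda$ independent of $j$.
Let $x_j\in\p E_j$ stay away from $\p X$, and let $r_j\to0$. Then the rescalings of $E_j$ by
$1/r_j$ at $x_j$ subconverge to a perimeter minimizer in $\R^n$ with $0$ on its boundary.
If this limit lies in a half-space, it is a half-space, and $x_j$ is a regular point
for large $j$ in the subsequence.
\end{itemize}

\subsection{Cutting off the singular set}
The next lemma is a version of Gromov's regularization of mean convex domains
\cite{Gro14}. We include a proof, which uses Richberg's patching method.

\begin{lemma}\label{lem:round}
Let $E$ be a $\mu$-bubble for $k$, let $U$ be an open neighbourhood of its singular set
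$S$, and let $\e>0$. There is a cut $D'\subset E$ which agrees with $E$ outside a compact
subset of $U$ and satisfies $H(\p D')>k-\e$.
\end{lemma}

\begin{proof}
Call a function \emph{good} at a point if it is smooth nearby, its gradient does not
vanish, and its sublevel set through the point has $H>k-\e$ there. We may assume that
$U$ is disjoint from $\p X$. Choose an open $U_0\supset S$ and $\chi\in C_c^\infty(U;[0,1])$
with $\chi=1$ near $\overline U_0$. Let $d$ be the signed distance from $\p E$, positive in $E$.
For small $s>0$ put
\[
f_0=s\chi-d,\qquad C=\{f_0\leq0\},\qquad Z=\{f_0=0\}\cap\overline U_0 .
\]
Since $\p E\setminus U_0$ is compact and smooth, $f_0$ is good on $\{f_0=0\}\setminus U_0$.

Let $z\in Z$ and let $y\in\p E$ be nearest to $z$. By (B2), $y$ is regular. Take a small
piece of $\p E$ around $y$ and bend it out of $E$, keeping its tangent plane at $y$ and
decreasing all its principal curvatures by a small amount $\delta$. Then $z$ is not a focal
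point of the bent piece. Hence its normal exponential map defines a smooth distance function
$d_z\geq d$ near $z$ with $d_z(z)=s$. By the Riccati equation, the mean curvature of
$\{d_z\geq s\}$ at $z$ is at least $k(y)-(n-1)\delta-C_0s$, where $C_0$ is a bound for the Ricci
curvature. So $s-d_z$ is good at $z$ if $s$ and $\delta$ are small. For small $r$ and then small
$\delta'>0$, the function
\[
f_z=s-d_z+\delta'\bigl(r^2-\dist(z,\cdot)^2\bigr)
\]
is good on the closed ball $\overline B_{2r}(z)\subset U$. It is positive at $z$. Since
$s-d_z\leq f_0$, it is negative on $C\cap\p B_{2r}(z)$.

Choose finitely many of these functions, $f_1,\dots,f_m$, such that the sets $\{f_i>0\}$
cover $Z$. Let $C'$ be the set of points of $C$ at which $f_i\leq0$ for every $f_i$ defined there.
It is compact and disjoint from $Z$. By Sard's theorem we can add small constants to
$f_1,\dots,f_m$ so that, at each point of $C'$, those of $f_0,\dots,f_m$ which vanish have
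linearly independent gradients.

Fix a smooth function $\theta$ with $\theta=0$ on $(-\infty,-1]$, $\theta''>0$ on $(-1,\infty)$
and $\theta(0)=1$. For large $\Lambda$ put
\[
\Phi=\sum_{i=0}^m\theta(\Lambda f_i),\qquad D'=\{x\in C:\Phi(x)\leq1\},
\]
where each term is extended by zero outside its ball. Then $D'\subset C'$, the function
$\Phi$ is smooth near $D'$, and $D'$ agrees with $E$ outside a compact subset of $U$.

It remains to show that $\Phi$ is good on $D'\cap\{\Phi=1\}$ for large $\Lambda$. Consider points
$x_\Lambda$ of this set with $\Lambda\to\infty$. Pass to a subsequence such that $x_\Lambda\to x$ and
$\max\{\Lambda f_i(x_\Lambda),-1\}\to t_i$. The set $J=\{i:t_i>-1\}$ is non-empty, and
$f_i(x)=0$ for $i\in J$. Thus
$\Lambda^{-1}\nabla\Phi(x_\Lambda)\to\sum_{i\in J}\theta'(t_i)\nabla f_i(x)\neq0$. With $\top$ denoting
the part tangent to the level set of $\Phi$,
\[
\Lambda^{-1}|\nabla\Phi|\,H=\sum_i\theta'(\Lambda f_i)\tr^\top\nabla^2f_i
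+\Lambda\sum_i\theta''(\Lambda f_i)\,|(\nabla f_i)^\top|^2 .
\]
If $|J|\geq2$, linear independence gives $H(x_\Lambda)\to\infty$. If $J=\{i\}$, then
$\liminf H(x_\Lambda)$ is at least the mean curvature of $\{f_i\leq0\}$ at $x$, which exceeds
$k(x)-\e$.
\end{proof}

\subsection{A trace inequality}
Lemma \ref{lem:round} keeps the bound on the mean curvature but loses the minimizing
property. The next proposition keeps enough of both. We write $h=h^+-h^-$ with
$h^\pm=\max\{\pm h,0\}$.

\begin{proposition}\label{prop:trace}
Let $h\in C^\infty(X)$ satisfy $H(\p_\pm X)>\pm h$, and let $\e>0$. There are a cut $D$ and a
measurable function $\beta:\p D\to[-1,1]$ such that
\begin{equation}\label{eq:Hbeta}
H(\p D)>h^+-\beta h^-\geq h,
\end{equation}
and such that every Lipschitz function $\phi\geq0$ on $D$ satisfies
\begin{equation}\label{eq:trace}
\int_{\p D}\beta\phi-\int_{\p_-X}\phi\ \leq\ \int_D|\nabla\phi|+(h+\e)\phi .
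\end{equation}
\end{proposition}

\begin{proof}
We may decrease $\e$ so that $H(\p_+X)>h+\e/2$. Put $K=2\max|h|$. Let $\delta>0$ be a
number which will be fixed in Step 4, depending only on $X$, $g$, $h$ and $\e$.

\emph{Step 1: a layer of small volume.} Call a cut a \emph{barrier} if its frontier has
$H>h+\e/2$. Removing a thin collar of $\p_+X$ gives a barrier. Choose a barrier $D_0$ whose
volume exceeds the infimum over all barriers by less than $\delta$. Choose $0<\e'<\e/4$ such
that $k=h+\e/2+\e'$ still satisfies $H(\p D_0)>k$. Let $E$ be a $\mu$-bubble for $k$ in $D_0$.
By Lemma \ref{lem:round}, $E$ contains a barrier. Therefore
$\vol(D_0\setminus\inte E)<\delta$. Choose $\chi\in C^\infty(X;[0,1])$ which equals $1$ near
$D_0\setminus\inte E$ and whose support has volume less than $2\delta$.

\emph{Step 2: placing the singular set.} For $\tau>0$ choose
$\zeta_\tau\in C^\infty(D_0;[0,1])$ which vanishes on $\p D_0$ and equals $1$ at distance at least
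$\tau$ from $\p D_0$. Let $F_\tau$ be a $\mu$-bubble in $D_0$ for
\[
k_\tau=k+K\chi\zeta_\tau .
\]
As $k_\tau\geq k$, submodularity of the perimeter gives
$\A_{k_\tau}(F_\tau\cup E)+\A_k(F_\tau\cap E)\leq\A_{k_\tau}(F_\tau)+\A_k(E)$. So
$F_\tau\cup E$ is also a minimizer, and we may assume that $F_\tau\supset E$. Then $\chi=1$ near
$\p F_\tau$.

We claim that, for small $\tau$, all singular points of $\p F_\tau$ have distance greater than
$\tau$ from $\p D_0$. Extend the outer normal of $\p D_0$ to a vector field of length at most one,
supported near $\p D_0$. The divergence theorem gives
$\Per(G\cap D_0)\leq\Per(G)+C\vol(G\setminus D_0)$ for every Caccioppoli set $G$. Since the
$k_\tau$ are uniformly bounded, comparison with $G\cap D_0$ shows that the $F_\tau$ satisfy the
inequality in (B3) with $\Lambda$ independent of $\tau$. If the claim failed along a sequence
$\tau_j\to0$, we would rescale by $\tau_j^{-1/2}$ at the offending singular points. The rescalings
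of $D_0$ converge to a half-space, so these points would be regular by (B3). This proves the claim.

Fix such a $\tau$ and write $F=F_\tau$. The singular set of $F$ has an open neighbourhood $U$ with
$k_\tau=k+K$ on $\overline U$. Lemma \ref{lem:round} gives a cut $D\subset F$ which agrees with
$F$ outside $U$ and has $H(\p D)>k_\tau-\e/4$. Hence
\begin{equation}\label{eq:twoH}
H>h+\e/4\ \text{ on }\p D,\qquad H>h+K\geq|h|\ \text{ on }\p D\cap\overline U .
\end{equation}
Put $\beta_0=-1$ on $\p D\cap\overline U$ and $\beta_0=1$ on the rest of $\p D$.

\emph{Step 3: using minimality.} Let $\phi\geq0$ be Lipschitz on $D$ and zero near $\p_-X$. Put
$G_t=\{\phi>t\}\subset D$. Removing $G_t$ from $F$ deletes the part
$G_t\cap\p D\setminus\overline U$ of $\p F$. It creates new boundary only in $\{\phi=t\}$ and in
$G_t\cap\p D\cap\overline U$. So for almost every $t>0$ the inequality
$\A_{k_\tau}(F)\leq\A_{k_\tau}(F\setminus G_t)$ gives
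\[
\int_{G_t\cap\p D}\beta_0\leq\Ha^{n-1}(\{\phi=t\})+\int_{G_t}k_\tau .
\]
Integrate over $t$ and use the coarea formula. A general $\phi\geq0$ can be cut off linearly in a
shrinking collar of $\p_-X$. We obtain
\begin{equation}\label{eq:pretrace}
\int_{\p D}\beta_0\phi\leq\int_{\p_-X}\phi+\int_D|\nabla\phi|+(k+K\chi)\phi .
\end{equation}

\emph{Step 4: absorbing $K\chi$.} Solve $\Delta w=K\chi$ on $X$ with $w=0$ on $\p X$. The
$W^{2,2n}$-estimate and the Sobolev embedding give
$|\nabla w|\leq\mu:=C(X,g)K(2\delta)^{1/(2n)}$. Integrating by parts,
\[
\int_DK\chi\phi\leq\mu\Bigl(\int_{\p D}\phi+\int_{\p_-X}\phi+\int_D|\nabla\phi|\Bigr).
\]
Insert this into \eqref{eq:pretrace}, divide by $1+\mu$, and put $\beta=(\beta_0-\mu)/(1+\mu)$.
Fix $\delta$ so small that $2\mu(\max|h|+\e)<\e/4$. Then $k/(1+\mu)\leq h+\e$, which gives
\eqref{eq:trace}. On $\p D\cap\overline U$ we have $\beta=-1$ and $h^+-\beta h^-=|h|$. Elsewhere
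$\beta\geq1-2\mu$ and $h^+-\beta h^-\leq h+\e/4$. So \eqref{eq:Hbeta} follows from \eqref{eq:twoH}.
\end{proof}

\section{Mean convex sub-bands}\label{sec:subbands}

From now on $n\geq3$ and $c_n=4\frac{n-1}{n-2}$. For a Lipschitz function $h$ put
\[
P(g,h)=\Sc(g)+\tfrac n{n-1}h^2-2|\nabla h|,\qquad
B(g,h)=H(\p_\pm X,g)\mp h\ \text{ on }\p_\pm X .
\]

\begin{lemma}\label{lem:conformal}
Let $(\Omega^n,g)$ be compact with boundary and let $h$ be Lipschitz. Suppose that
$P(g,h)\geq2\e|h|+c$ almost everywhere, with $\e,c>0$, and that every smooth $\psi$ satisfies
\begin{equation}\label{eq:robin}
-\int_{\p\Omega}H\psi^2\leq\int_\Omega\bigl(|\nabla h|-h^2+\e|h|\bigr)\psi^2+2|h||\psi||\nabla\psi| .
\end{equation}
Then $g$ is conformal to a psc metric with mean convex boundary.
\end{lemma}

\begin{proof}
We have $4|h||\psi||\nabla\psi|\leq c_n|\nabla\psi|^2+\frac{n-2}{n-1}h^2\psi^2$, and
$2-\frac{n-2}{n-1}=\frac n{n-1}$. Hence
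\[
Q(\psi):=\int_\Omega\bigl(c_n|\nabla\psi|^2+\Sc\,\psi^2\bigr)+2\int_{\p\Omega}H\psi^2
\geq\int_\Omega\bigl(P(g,h)-2\e|h|\bigr)\psi^2\geq c\int_\Omega\psi^2 .
\]
On each component minimize $Q$ subject to $\int_\Omega\psi^2+\int_{\p\Omega}\psi^2=1$. There is a
smooth positive minimizer $u$. It satisfies $-c_n\Delta u+\Sc\,u=\lambda u$ and
$c_n\p_\eta u+2Hu=\lambda u$, with $\lambda=Q(u)>0$. The left sides are positive multiples of the
scalar and the mean curvature of $u^{4/(n-2)}g$.
\end{proof}

\begin{theorem}\label{thm:core}
Let $(X,g)$ be a Riemannian band and $h$ a Lipschitz function with $B(g,h)>0$ and
$P(g,h)\geq c>0$ almost everywhere. Then $X$ has a sub-band on which $g$ is conformal to a psc
metric with mean convex boundary. In particular, $X$ is not obstructed.
\end{theorem}

\begin{proof}
After mollifying $h$ and decreasing $c$ we may assume that $h$ is smooth. Fix $\e>0$ with
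$4\e\max|h|<c$.

Apply Proposition \ref{prop:trace} to $-h$, with the roles of $\p_-X$ and $\p_+X$ exchanged. We
get a domain $X_1$, containing a neighbourhood of $\p_+X$, and a function $\beta_-$ on its
frontier. Discard the components of $X_1$ which do not meet $\p_+X$. Each remaining component is
a band whose $\p_-$-part is its frontier, and $H>-h$ there by \eqref{eq:Hbeta}. Apply Proposition
\ref{prop:trace} to $h$ on each of these bands. The union of the resulting cuts is a sub-band
$\Omega$ of $X$, with a function $\beta_+$ on $\p_+\Omega$. We have
\begin{equation}\label{eq:bothH}
H>h^+-\beta_+h^-\ \text{ on }\p_+\Omega,\qquad H>h^--\beta_-h^+\ \text{ on }\p_-\Omega .
\end{equation}
Every Lipschitz function $\phi\geq0$ on $\Omega$ satisfies
\begin{align*}
\int_{\p_+\Omega}\beta_+\phi-\int_{\p_-\Omega}\phi&\leq\int_\Omega|\nabla\phi|+(\e+h)\phi,\\
\int_{\p_-\Omega}\beta_-\phi-\int_{\p_+\Omega}\phi&\leq\int_\Omega|\nabla\phi|+(\e-h)\phi .
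\end{align*}
The first line is \eqref{eq:trace}. The second is \eqref{eq:trace} for $X_1$, applied to extensions
of $\phi$ which decrease linearly to zero in a shrinking outer collar of $\p_+\Omega$. Put
$\phi=h^-\psi^2$ in the first line and $\phi=h^+\psi^2$ in the second, and add. By \eqref{eq:bothH} the
left side is at least $-\int_{\p\Omega}H\psi^2$. The right side is at most that of
\eqref{eq:robin}. Lemma \ref{lem:conformal} concludes the proof.
\end{proof}

We also need a one-sided version. The choice of $h$ in its proof is the shielding function of
\cite{LUY24,CRZ23}.

\begin{corollary}\label{cor:exhaust}
Let $(V^n,g)$ be a complete connected manifold with $\Sc>0$. Every compact subset of $V$ lies in
the interior of a compact domain which admits a psc metric with mean convex (possibly empty)
boundary.
\end{corollary}

\begin{proof}
We may assume that $V$ is not compact. Enlarge the given set to a connected compact domain $V_0$
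whose complement has no bounded component. Choose a smooth function $\rho$ with compact
sublevel sets, $|\nabla\rho|\leq1$, and $\rho<-1$ on $V_0$. Choose a smooth $\sigma>0$ on $\R$ with
$\sigma\circ\rho<\Sc$. The solution of $2k'=-k^2-\sigma$, $k(0)=0$, tends to $-\infty$ at a finite
time $R$. Let $V_1$ be a connected compact domain containing $\{\rho\leq R\}$ in its interior, and
let $L>|H|$ on $\p V_0\cup\p V_1$.

Truncating $k$, we find a smooth non-increasing function $k_1$ which equals $L$ on $(-\infty,-1]$,
equals $-L$ on $[R,\infty)$, and satisfies $2|k_1'|\leq k_1^2+\sigma$ wherever $k_1<0$. Put
$h=k_1\circ\rho$. Then $P(g,h^-)$ has a positive lower bound almost everywhere on $V_1$. Each
component of $V_1\setminus\inte V_0$ is a band, with $\p_-$ in $\p V_0$ and $\p_+$ in $\p V_1$, and
Proposition \ref{prop:trace} applies to it. Let $\Omega$ be the union of $V_0$ and the resulting
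cuts. The function $\phi=h^-\psi^2$ vanishes on $V_0$. So \eqref{eq:Hbeta} and \eqref{eq:trace}
give \eqref{eq:robin} on $\Omega$, with $h^-$ in place of $h$. For small $\e$, Lemma
\ref{lem:conformal} applies.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

Throughout this section $X$ is obstructed. We deduce both the inequality and the rigidity from
Theorem \ref{thm:core} by perturbing $g$ and $h$, in the tradition of Bourguignon and
Kazdan--Warner. For smooth $v$ put $g_s=e^{2sv}g$ and $h_s=e^{-sv}h$. Then
\begin{equation}\label{eq:confvar}
\begin{aligned}
e^{2sv}P(g_s,h_s)&=P(g,h)-2(n-1)s\Delta v-2\bigl(|\nabla h-sh\nabla v|-|\nabla h|\bigr)+O(s^2),\\
e^{sv}B(g_s,h_s)&=B(g,h)+(n-1)s\,\p_\eta v .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:equality}
Let $h$ be Lipschitz with $B(g,h)\geq0$ and $P(g,h)\geq0$ almost everywhere. Then $B(g,h)=0$, and
$P(g,h)$ has no positive essential lower bound on any non-empty open set.
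\end{lemma}

\begin{proof}
Suppose that $P\geq c>0$ on a non-empty open set $U$. Take a Morse function $f$ with
$\p_\eta f>0$ on $\p X$, and move its critical points into $U$ by a diffeomorphism. For large
$\Lambda$ the function $v=-e^{-\Lambda f}$ satisfies $\p_\eta v>0$, and
$-(n-1)\Delta v-|h||\nabla v|>0$ on $X\setminus U$. By \eqref{eq:confvar}, the pair $(g_s,h_s)$
contradicts Theorem \ref{thm:core} for small $s>0$.

Suppose that $B>0$ on an open disc $U\subset\p X$. Enlarge $X$ by pushing the boundary outward
over a compact part of $U$, and choose $f$ with its critical points in the added region. On $X$,
the function $f$ has no critical points, and $\p_\eta f>0$ on $\p X\setminus U$. We conclude in the
same way.
\end{proof}

\begin{proof}[Proof of part (1)]
Assume that $\wid(X,g)\geq b-a$. We show that $(X,g)$ is the asserted warped product.

\emph{Step 1: a product structure.} Let $d_\pm$ be the distance from $\p_\pm X$. Both
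\[
\phi_1=\min\{a+d_-,b\}\quad\text{and}\quad\phi_2=\max\{b-d_+,a\}
\]
are $1$-Lipschitz, equal $a$ on $\p_-X$, and equal $b$ on $\p_+X$. Suppose that $d_-+d_+>b-a$ at an
interior point $x$. Then we can choose $c$ with $\phi_2(x)<c<\phi_1(x)$. The function
$\phi=\max\{\phi_2,\min\{\phi_1,c\}\}$ has the same three properties and is constant near $x$. By
\eqref{eq:model}, $h=h_\varphi\circ\phi$ satisfies $B\geq0$ and $P\geq0$, with
$P\geq2|h_\varphi'(c)|>0$ near $x$. This contradicts Lemma \ref{lem:equality}.

Hence $d_-+d_+=b-a$ everywhere. Every normal geodesic from $\p_\mp X$ is therefore minimizing
until it reaches $\p_\pm X$ at time $b-a$. So $t=a+d_-=b-d_+$ is smooth, and
$X=\hat N\times[a,b]$ with $g=g_t+dt^2$. Put $h=h_\varphi(t)$. Lemma \ref{lem:equality} gives
$P(g,h)=0$ and $B(g,h)=0$.

\emph{Step 2: linearization.} As $\nabla h$ does not vanish, $P$ and $B$ are differentiable at
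$(g,h)$. For a variation $(\dot g,\dot h)$ put
\[
I(\dot g,\dot h)=\int_X\varphi\dot P+2\int_{\p X}\varphi\dot B .
\]
By \eqref{eq:confvar} and $h'<0$, the conformal variation $(2vg,-vh)$ has
\[
\dot P=-2(n-1)\Delta v-2h\,\p_tv=-2(n-1)\varphi^{-1}\dive(\varphi\nabla v),\qquad
\dot B=(n-1)\p_\eta v .
\]
By the solvability of the Neumann problem, conformal variations realize exactly the pairs
$(\dot P,\dot B)$ with $I=0$. If some variation had $I>0$, we could add a conformal one to make
$\dot P$ and $\dot B$ equal to a positive constant. That would contradict Theorem \ref{thm:core}.
By linearity, $I$ vanishes identically.

\emph{Step 3: the equations.} We use variations supported in the interior. Let $A_t$ and $H_t$ be
the second fundamental form and the mean curvature of the boundary of $\hat N\times[a,t]$ at
level $t$. Varying $h$ alone gives $\dot P=\frac{2n}{n-1}h\dot h+2\p_t\dot h$. Hence
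$\frac n{n-1}h\varphi=\dive(\varphi\p_t)=\varphi'+H_t\varphi$, that is, $H_t=h$. Varying $g$ alone gives
\[
\dot P=\dive\dive\dot g-\Delta\tr\dot g-\langle\Ric,\dot g\rangle-h'\dot g(\p_t,\p_t),
\]
and therefore
\begin{equation}\label{eq:static}
\nabla^2\varphi-(\Delta\varphi)g-\varphi\Ric-h'\varphi\,dt^2=0 .
\end{equation}
Here $\nabla^2\varphi=\varphi''dt^2+\varphi'A_t$. The $tt$-component of \eqref{eq:static} reads
$\Ric(\p_t,\p_t)=-\frac{h^2}{n-1}-h'$. The Riccati equation $\p_tH_t=-|A_t|^2-\Ric(\p_t,\p_t)$ now
gives $|A_t|^2=H_t^2/(n-1)$. So $A_t=(\varphi'/\varphi)g_t$, and $g_t=\varphi^2\hat g$ for a fixed metric
$\hat g$. On vectors tangent to $\hat N$, equation \eqref{eq:static} says that
$\Ric=-\bigl(\varphi''/\varphi+(n-2)(\varphi'/\varphi)^2\bigr)g_t$. By the formula for the Ricci tensor of a
warped product, $\hat g$ is Ricci flat.
\end{proof}

\begin{proof}[Proof of part (2)]
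Put $h=(n-1)\kappa$. By \eqref{eq:model} and Lemma \ref{lem:equality}, $\Sc=-n(n-1)\kappa^2$ and
$H(\p_\pm X)=\pm(n-1)\kappa$. We now vary only the metric. For $\dot g=2vg$,
\[
\dot P=2(n-1)(-\Delta v+n\kappa^2v),\qquad\dot B=(n-1)(\p_\eta v\mp\kappa v)\ \text{ on }\p_\pm X .
\]
Let $u>0$ be the first eigenfunction of the problem $-\Delta u+n\kappa^2u=\lambda u$,
$\p_\eta u\mp\kappa u=\lambda u$. If $\lambda\neq0$, then $v=\lambda u$ makes $\dot P$ and $\dot B$ positive,
contradicting Theorem \ref{thm:core}. So $\lambda=0$. By the Fredholm alternative, conformal
variations realize exactly the pairs with $\int_Xu\dot P+2\int_{\p X}u\dot B=0$. As in Step 2, this
identity must then hold for every $\dot g$. Hence $\nabla^2u-(\Delta u)g-u\Ric=0$.

Since $\Delta u=n\kappa^2u$, the metric $\tilde g=g+u^2d\theta^2$ on $X\times S^1$ satisfies
$\Ric=-n\kappa^2\tilde g$. Its boundary has mean curvature $H+\p_\eta u/u=\pm n\kappa$. Now the
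splitting argument of Croke and Kleiner \cite{CK92} applies. Near an interior point where $d_-+d_+$
is minimal, the Riccati comparison gives $\tilde\Delta d_\mp\leq\pm n\kappa$ in the barrier sense. By
the strong maximum principle $d_-+d_+$ is constant, and equality in the comparison gives
$\tilde g=e^{2\kappa t}\tilde g_0+dt^2$ with $t=d_-$.

The Einstein equation forces $\tilde g_0=\hat g+u_0^2d\theta^2$ to be Ricci flat, where $\hat g$ and
$u_0$ are the restrictions of $g$ and $u$ to $\hat N=\p_-X$. Then $u_0$ is harmonic, hence constant,
and $\hat g$ is Ricci flat. Finally $g=e^{2\kappa t}\hat g+dt^2$.
\end{proof}

\section{Separating hypersurfaces and surgery}\label{sec:topology}

We use the surgery theorem of Gromov--Lawson \cite{GL80b} and Schoen--Yau \cite{SY79} in the
following form.

\begin{theorem}[{see \cite[Theorem 1.5]{EF21}}]\label{thm:bordism}
Let $W$ be a bordism between closed manifolds $Y_0$ and $Y_1$ of dimension at least $5$. Let
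$W\to\mathcal B$ be a map under which a stable vector bundle on $\mathcal B$ pulls back to the stable
tangent bundle of $W$. If $Y_1\to\mathcal B$ is $2$-connected and $Y_0$ admits psc, then $Y_1$ admits psc.
\end{theorem}

The frontiers of any two cuts of a band $\mathcal B$ are bordant in this sense. Indeed, the zero set
of a generic homotopy between defining functions is a two-sided hypersurface in
$\mathcal B\times[0,1]$.

For $n\geq5$, let $\Sigma_X$ be the level of a self-indexing Morse function on $(X^n;\p_-X,\p_+X)$
between the critical points of index $2$ and those of index $3$. Then $X$ arises from a collar of
$\Sigma_X$ by attaching handles of index at least $3$. So $\Sigma_X\to X$ is $2$-connected. For
$X=Y\times[-1,1]$ we take $\Sigma_X=Y\times\{0\}$.

\begin{lemma}\label{lem:double}
Suppose that the band $X^n$ is not obstructed.
\begin{enumerate}
\item The band $X\times S^1$ has a cut whose frontier admits psc.
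\item If $n\geq5$, then $\Sigma_X\times S^1$ admits psc.
\item If $n\leq7$, then $X$ has a cut whose frontier admits psc.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega=D_+\setminus\inte D_-$ carry a psc metric with mean convex boundary. Choose a smooth
$f:X\to\R$ with regular values $\pm1$ and $D_\pm=\{f\leq\pm1\}$. The set
$\{(x,\theta):f(x)\leq\cos\theta\}$ is a cut of $X\times S^1$, and its frontier is the double of $\Omega$.
The double of a psc manifold with mean convex boundary admits psc \cite[Theorem 5.7]{GL80a}. This
proves (1), and (2) follows from Theorem \ref{thm:bordism} with $\mathcal B=X\times S^1$.

For (3), minimize the perimeter, in the psc metric, among sets between $D_-$ and $D_+$. By mean
convexity and (B2), the frontier of a minimizer is a smooth two-sided stable minimal hypersurface in
the interior of $\Omega$. It admits psc by \cite{SY79}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
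It remains to treat a band which is not obstructed. By parts (2) and (3) of Lemma \ref{lem:double},
it has a cut with frontier $\Sigma$ such that $\Sigma\times S^1$ admits psc. After discarding
components of $\Sigma$ we may assume that every component of $X\setminus\Sigma$ meets $\p X$. Scale the
metric on $\Sigma\times S^1$ so that $\Sc>n(n-1)$, lift it to $\Sigma\times\R$, and place a long piece
$\Sigma\times[-L,L]$ on a tubular neighbourhood of $\Sigma$. The condition $\Sc>n(n-1)$ is open and
invariant under diffeomorphisms. So the relative $h$-principle for open manifolds
\cite[2.2.2]{Gro86} extends this metric over $X$ with $\Sc>n(n-1)$. The width tends to infinity with $L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:equiv}]
Lemma \ref{lem:double} gives (1)$\Rightarrow$(2), and the Main Theorem gives (2)$\Rightarrow$(3). If
$Y\times\R$ has a complete psc metric, apply Corollary \ref{cor:exhaust} to $Y\times\{0\}$. The resulting
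domain is a sub-band of $Y\times[-L,L]$ for large $L$. This proves (2)$\Rightarrow$(4). Lifting a psc
metric from $Y\times S^1$ to $Y\times\R$ shows that each of (3) and (4) implies (1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criteria}]
Case (1), and case (2) for $n\leq7$, follow from Lemma \ref{lem:double}. Let $8\leq n\leq12$. By
hypothesis $\Sigma_X$ has no psc metric. It is oriented, spin or totally nonspin whenever $X$ is,
because its inclusion is $2$-connected with trivial normal bundle. By Theorem \ref{thm:eleven},
proved below, $\Sigma_X\times S^1$ has no psc metric. So $X$ is obstructed by Lemma \ref{lem:double}.
\end{proof}

\section{Dimension twelve}\label{sec:twelve}

In this section we prove Theorem \ref{thm:eleven}. A minimizing hypersurface in a generic
$12$-manifold may be singular, as far as is known, but its singular set is totally disconnected. We
double the hypersurface along a mean convex boundary close to this set, and we map the second copy to
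a point. The input from regularity theory is the following.

\begin{theorem}[{\cite[Theorem 1.2]{CMSW25}}]\label{thm:generic}
Let $(Z^n,g)$ be closed and oriented, and let $0\neq\alpha\in H_{n-1}(Z;\mathbb Z)$. After an
arbitrarily $C^\infty$-small perturbation of $g$, the support of every mass minimizing integral
current in $\alpha$ is a smooth hypersurface outside a closed set. This set is empty if $n\leq11$, and
has Hausdorff dimension less than $n-11$ otherwise.
\end{theorem}

The next lemma is a conformal blow-up of the kind used in \cite{BHHSZ26,BW26,BZ26}. We give a direct
proof which needs only a bound on the Hausdorff measure.

\begin{lemma}\label{lem:blowup}
Let $\Sigma$ be the regular part and $S$ the singular set of a compact perimeter minimizing boundary in
a psc manifold $(Z^{12},g)$. If $\Ha^1(S)=0$, then $\Sigma$ admits a complete psc metric.
\end{lemma}

\begin{proof}
By stability there is a smooth $u_0>0$ on $\Sigma$ with
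$-\Delta u_0\geq(|A|^2+\Ric(\nu,\nu))u_0$; see \cite{FCS80}. The Gauss equation reads
$\Sc_\Sigma=\Sc_Z-2\Ric(\nu,\nu)-|A|^2$. Let $\mathcal L=-\frac{40}9\Delta+\Sc_\Sigma$ be the conformal
Laplacian of $\Sigma$. For positive functions and $0\leq\vartheta\leq1$ we have
\begin{equation}\label{eq:concave}
-\frac{\Delta(v^\vartheta w^{1-\vartheta})}{v^\vartheta w^{1-\vartheta}}
\geq-\vartheta\frac{\Delta v}v-(1-\vartheta)\frac{\Delta w}w .
\end{equation}
In particular $u_1=u_0^{9/20}$ satisfies $\mathcal Lu_1\geq\Sc_Z\,u_1>0$. We may assume that
$S\neq\emptyset$.

\emph{Step 1: a potential.} For $x\in S$ let $\rho$ be the distance from $x$ in $Z$. Minimality gives
$\Delta\rho^2\geq22-C\rho^2$ on $\Sigma$ near $x$. Hence $-\Delta\rho^{-8}\geq4\rho^{-10}$ for
$\rho\leq\rho_0$, with $\rho_0$ independent of $x$. Multiplying $\rho^{-8}$ by a fixed cutoff, we get smooth
functions $\Gamma_x\geq0$ on $\Sigma$ which equal $\rho^{-8}$ for $\rho\leq\rho_0$ and satisfy
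$-\Delta\Gamma_x\geq4\Gamma_x^{5/4}-C$.

For each $j\geq1$ cover $S$ by finitely many open balls with centres $x_{ji}\in S$ and radii
$r_{ji}<\rho_0/2$, such that $\sum_ir_{ji}<2^{-j}$. The function
\[
G=1+\sum_{j,i}r_{ji}\Gamma_{x_{ji}}
\]
is smooth on $\Sigma$. By Jensen's inequality and by construction,
\begin{equation}\label{eq:G}
-\Delta G\geq4(G-1)^{5/4}-C,\qquad G\geq2^{-8}r_{ji}^{-7}\ \text{ on }B_{2r_{ji}}(x_{ji}).
\end{equation}
So $G\to\infty$ and $-\Delta G/G\to\infty$ at $S$, and the sublevel sets of $G$ are compact.

\emph{Step 2: $u_0$ has a positive lower bound.} We have $\Delta u_0\leq C_0u_0$ for some $C_0>0$. Put
$w=1+G^{-1/8}$. By \eqref{eq:G}, $\Delta G\leq0$ and $\Delta w\geq C_0w$ on $\{G\geq L\}$ if $L$ is large.
Choose $c>0$ with $u_0\geq cw$ on $\{G\leq L\}$. For $\delta>0$ the function $u_0+\delta G-cw$ tends to
infinity at $S$. At a negative minimum its Laplacian would be at most $C_0(u_0-cw)<0$, which is
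impossible. Letting $\delta\to0$ gives $u_0\geq c$.

\emph{Step 3: the metric.} Put $u_2=u_0^{9/40}G^{31/40}$. By \eqref{eq:concave},
\[
\mathcal Lu_2/u_2\geq\Sc_Z-\Ric(\nu,\nu)-\tfrac{31}9\,\Delta G/G,
\]
which is positive outside a compact subset of $\Sigma$. So $u=u_1+\delta u_2$ satisfies $\mathcal Lu>0$ for
small $\delta>0$, and $\hat g=u^{4/9}g|_\Sigma$ has psc. Its length element is at least $c'G^{31/180}$ times
that of $g$. As $7\cdot31>180$, this factor is at least $c''/r_{ji}$ on $B_{2r_{ji}}(x_{ji})$.

A divergent path of finite $\hat g$-length has finite $g$-length, so it converges to a point $x\in S$.
For every large $j$, choose a ball $B_{r_{ji}}(x_{ji})$ containing $x$. The last portion of the path
inside the ball of twice the radius has $g$-length at least $r_{ji}$, hence $\hat g$-length at least $c''$.
These portions shrink to the end of the path as $j\to\infty$, a contradiction. So $\hat g$ is complete.
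\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eleven}]
Suppose that $Y\times S^1$ has a psc metric. We may assume that Theorem \ref{thm:generic} applies to it,
with $\alpha=[Y]$. Let $T$ be a minimizer in this class.

\emph{Step 1: a minimizing boundary.} The lift of $T$ to $Y\times\R$ is the boundary of an integer-valued
function of locally bounded variation, which drops by one under the deck transformation. The superlevel
sets of this function are the translates of a single set $E$. By the coarea formula, $\Per(E)$ is the mass
of $T$. If a set differs from $E$ by a bounded set, its boundary projects to a cycle in $\alpha$ whose mass
is at most its perimeter. Hence $E$ minimizes perimeter. By the lower density bound, $\p E$ is compact.
The set $E$ contains one end of $Y\times\R$ and misses the other. The singular set $S$ of $\p E$ projects
into that of $T$. Let $\Sigma=\p E\setminus S$.

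If $\dim Y\leq10$, then $S=\emptyset$ and $\Sigma$ admits psc \cite{SY79}. By Theorem \ref{thm:bordism}, so
does $Y$, a contradiction. From now on $\dim Y=11$, and so $\Ha^1(S)=0$.

\emph{Step 2: a psc piece.} The compact set $S$ is totally disconnected. It therefore has a neighbourhood
$U$ which is a finite union of open sets with disjoint closures, each closure lying in a convex ball. The
set $\Sigma\setminus U$ is compact and meets finitely many components of $\Sigma$. By Lemma \ref{lem:blowup}
and Corollary \ref{cor:exhaust}, it lies in a compact domain $\Omega\subset\Sigma$ which admits a psc metric
with mean convex boundary. The double $D\Omega$ admits psc.

By Lemma \ref{lem:round}, whose proof uses only (B2), we can change $E$ inside $U\setminus\Omega$ to a smooth
domain. Its frontier is a closed hypersurface $\Sigma'=\Omega\cup_{\p\Omega}N$ with $N\subset\overline U$.

\emph{Step 3: bordism.} Let $\pi=\pi_1Y$. Put $\mathcal G=\mathrm{Spin}$ if $Y$ is spin, and
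$\mathcal G=\mathrm{SO}$ if $Y$ is totally nonspin. Then $Y\to B\pi\times B\mathcal G$ is $2$-connected. Let
$f:\Sigma'\to B\pi$ be the projection to $Y$ followed by the classifying map. As $\Sigma'$ is the frontier of a
cut, $[\Sigma',f]=[Y\to B\pi]$ in the bordism group $\mathcal N=\Omega^{\mathcal G}_{11}(B\pi)$. By the choice
of $U$, the map $f|_N$ is null-homotopic. After a homotopy, $f$ is constant on $N$.

Take two copies of $\Sigma'\times[0,1]$ with opposite $\mathcal G$-structures and glue them along
$N\times\{1\}$. Map the first copy to $B\pi$ by $f$ and the second by the constant map. After smoothing
corners, this bordism shows that
\[
[Y\to B\pi]=[D\Omega,\ f\cup\mathrm{const}]+[\Sigma',\mathrm{const}]\quad\text{in }\mathcal N .
\]
The last term comes from $\Omega^{\mathcal G}_{11}$. We have $\Omega^{\mathrm{Spin}}_{11}=0$ by \cite{ABP67}, and
every class in $\Omega^{\mathrm{SO}}_{11}$ contains a psc manifold by \cite{GL80b}. Thus $[Y\to B\pi]$ is
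represented by a psc manifold. By Theorem \ref{thm:bordism}, $Y$ admits psc, a contradiction.
\end{proof}

\end{document}
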